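\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[The Hard Edge in Lattice Gauge Theory]
{The Hard Edge of the Laguerre Unitary Ensemble in the Dirac Spectrum of Strongly Coupled Lattice Gauge Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
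Shuryak and Verbaarschot conjectured that the smallest Dirac eigenvalues of a gauge theory with broken chiral symmetry follow the hard edge laws of the Laguerre unitary ensemble. We prove this for $U(N)$ lattice gauge theory in $d\geq3$ dimensions, with $a\geq2$ massless staggered flavours and Wilson coupling $\beta=o(N/\log N)$, in the limit $N\to\infty$. The convergence is uniform in the size of the lattice, so the infinite volume limit may be taken first. In particular the first eigenvalue spacing has the Painlev\'e ${\rm III'}$ distribution of Forrester and Witte. We also obtain chiral long range order at each fixed large $N$. The main tool is a Gaussian domination inequality for the fermion determinant, valid at every value of the gauge coupling.
\end{abstract}

\subjclass[2020]{60B20, 81T25, 82B44}
\keywords{random matrices, hard edge, eigenvalue spacing, lattice gauge theory, reflection positivity}
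\maketitle

\section{Introduction}

Let $v$ be a $K\times K$ positive definite Hermitian matrix with density proportional to $(\det v)^ae^{-\Tr v}$. Its eigenvalues $\lambda_1<\dots<\lambda_K$ form the Laguerre unitary ensemble ${\rm LUE}_{K,a}$, and have joint density proportional to
\begin{equation}
 \prod_{j=1}^K\lambda_j^ae^{-\lambda_j}\prod_{1\leq j<k\leq K}(\lambda_k-\lambda_j)^2 .
\end{equation}
As $K\to\infty$ with $k$ fixed one has the convergence in distribution \cite{Fo,TW}
\begin{equation}\label{HE}
 (4K\lambda_1,\dots,4K\lambda_k)\longrightarrow(x_1,\dots,x_k),
\end{equation}
where the points $0<x_1<x_2<\cdots$ make up the hard edge state ${\rm HE}_a$. Forrester and Witte \cite{FW} expressed the density $A_a(z)$ of the first spacing $x_2-x_1$ through a Painlev\'e ${\rm III'}$ transcendent and its isomonodromic system. For a recent account of the hard edge see \cite{FRS}.

One of the motivations given in \cite{FW} comes from quantum chromodynamics. A massless Dirac operator has the block form
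\begin{equation}\label{Dirac}
 D=\begin{pmatrix}0&X\\-X^*&0\end{pmatrix},
\end{equation}
with eigenvalues $\pm is_j$, where $s_1\leq s_2\leq\cdots$ are the singular values of $X$. Shuryak and Verbaarschot \cite{SV,Ve} conjectured that if chiral symmetry is spontaneously broken, then the smallest $s_j$ are of the order of the inverse volume and their rescaled squares form ${\rm HE}_a$. For square $X$ the parameter $a$ is the number of massless flavours. The conjecture agrees with the sum rules of Leutwyler and Smilga \cite{LS}. It is supported by non-rigorous sigma model calculations \cite{OTV,AS} and by lattice simulations, beginning with \cite{BB} for a related symmetry class.

There are very precise rigorous results at the hard edge when $X$ is a full matrix of independent entries \cite{TV,SSS,HC}. A Dirac operator, however, couples only neighbouring sites. The nearest rigorous results for operators of that kind are the bulk universality theorems for random band matrices \cite{YY,DYYY}, in which the number of non-zero entries in a row must grow at least as a power of the size of the system. On the side of gauge theory, Salmhofer and Seiler \cite{SS} proved chiral long range order for one staggered flavour with gauge group $U(N)$, $N\leq4$, in $d\geq4$ dimensions and at infinite coupling. To our knowledge the distribution of the Dirac eigenvalues has not been rigorously derived from a gauge theory in large volume.

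We do so here for the following standard model. Let $\Lambda=(\ZZ/L\ZZ)^d$ with $L$ a multiple of $4$, and put
\begin{equation}
 q=2d,\qquad V=L^d/2,\qquad n=NV .
\end{equation}
Each link $xy$ carries a matrix $U_{xy}=U_{yx}^*\in U(N)$. The $n\times n$ matrix $X$ has its block rows labelled by the even sites and its block columns by the odd sites. Its $(x,y)$ block is $U_{xy}$ if $x$ and $y$ are neighbours, and zero otherwise. The probability measure is
\begin{equation}\label{model}
 \frac1{Z(0)}\,e^{S(U)}(\det D)^a\,dU,\qquad S(U)=-\beta\sum_p{\rm Re}\Tr U_p,\qquad\beta\geq0 .
\end{equation}
Here $dU$ is the product Haar measure, $U_p$ is the product of the links round the plaquette $p$, and $\det D=|\det X|^2$. This is the Wilson action with $a$ massless staggered fermions. The staggered signs have been absorbed into the links. Their product round a plaquette is $-1$, which accounts for the sign in $S$.

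Define the scaled eigenvalues
\begin{equation}\label{scaled}
 \xi_j=\big(\Sigma NL^ds_j\big)^2,\qquad \Sigma=\frac{\sqrt{2d-1}}{2d}.
\end{equation}
The constant $\Sigma$ is the value of the chiral condensate predicted at large $N$ and strong coupling \cite{KMNP}. Fix $d\geq3$ and an integer $a\geq2$, and consider any sequence of parameters $(N,\beta,L)$ with
\begin{equation}\label{regime}
 N\to\infty,\qquad \frac{\beta\log N}{N}\to0,\qquad\text{no condition on }L .
\end{equation}
Our main result, Theorem \ref{main}, is that $(\xi_1,\dots,\xi_k)$ then converges in distribution to $(x_1,\dots,x_k)$ for every $k$. In particular, for each fixed $\beta$,
\begin{equation}\label{spacing}
 \lim_{N\to\infty}\ \sup_L\ \sup_{z\geq0}\ \Big|\PP(\xi_2-\xi_1\leq z)-\int_0^zA_a(z')\,dz'\Big|=0 .
\end{equation}
Thus a single large value of $N$ gives the hard edge laws to a prescribed accuracy on every lattice, however large. Condition (\ref{regime}) is one of strong coupling. We do not treat the continuum limit, nor exact convergence at fixed $N$, nor the cases $a=0,1$.

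Section 2 establishes Gaussian domination for (\ref{model}) at all $\beta\geq0$. It uses the reflection positivity of Osterwalder and Seiler \cite{OS} (compare Lieb \cite{Li}) and the method of Fr\"ohlich, Israel, Lieb, Simon and Spencer \cite{FSS,FILS}. In \cite{SS} the quadratic interaction needed by this method comes from integrating out the links, which requires $\beta=0$. We produce it instead by a random perturbation which leaves the mean determinant unchanged. Section 3 deduces that $X^{-1}$ is evenly spread over the lattice, and Section 4 controls its dependence on a single link. In Section 5 these estimates close a loop equation, which shows that a random $K\times K$ compression of $(XX^*)^{-1}$ is asymptotically the inverse of an ${\rm LUE}_{K,a}$ matrix. The idea of reading the hard edge from a compression of the inverse is due to Tao and Vu \cite{TV}.

We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms, and $\EE$ for expectation under (\ref{model}). Constants $C,c>0$ may depend on $d$ and $a$, but never on $N$, $\beta$ or $L$.

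\section{Reflection Positivity}

In this section $N\geq1$, $a\geq1$ and $\beta\geq0$ are arbitrary.

\subsection{The Reflection Form}
Attach a complex $a\times a$ source matrix $\mu_x$ to each site, and set
\[
 J_{\rm e}=\bigoplus_{x\ \rm even}1_N\otimes\mu_x,\qquad J_{\rm o}=\bigoplus_{y\ \rm odd}1_N\otimes\mu_y^* .
\]
Writing $X$ also for $X\otimes1_a$, define
\begin{equation}\label{Zdef}
 Z(\mu)=\int e^{S}\det\begin{pmatrix}J_{\rm e}&X\\-X^*&J_{\rm o}\end{pmatrix}dU .
\end{equation}
The polynomial $\det X$ is not identically zero (see (\ref{RW}) below), so it vanishes only on a null set. Therefore
\begin{equation}\label{Zratio}
 Z(\mu)/Z(0)=\EE\det\big(1+X^{-1}J_{\rm e}(X^{-1})^*J_{\rm o}\big).
\end{equation}

By a \emph{cut} we mean a pair of antipodal hyperplanes, perpendicular to a coordinate axis and lying midway between sites. It divides $\Lambda$ into halves $\Lambda_\pm$. These are exchanged by a reflection $\theta$, which reverses the parity $\epsilon_x=\pm1$ of each site. Let $\partial$ be the set of sites of $\Lambda_+$ adjacent to the cut. For a function $\omega$ on $\Lambda$, let $\omega^\pm$ be the $\theta$-invariant function which agrees with $\omega$ on $\Lambda_\pm$.

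The severed links are disjoint and the integrand of (\ref{Zdef}) is gauge invariant, so we may fix $U_{x,\theta x}=\epsilon_x1_N$ for $x\in\partial$. Let $u$ denote the links inside $\Lambda_+$, and put $u'_{xy}=U_{\theta x,\theta y}$. Then
\[
 S=S_+(u)+S_+(u')+\beta\sum{\rm Re}\Tr\big(u_{xy}(u'_{xy})^*\big),
\]
where $S_+$ is the action of the plaquettes in $\Lambda_+$, and the sum is over the links in $\partial$ parallel to the cut. Expanding the exponential of the last term shows that
\begin{equation}\label{form}
 (F,F'):=\int e^SF(u)\overline{F'(u')}\,du\,du'
\end{equation}
is a positive semidefinite Hermitian form.

Let $A(u,\mu)$ be the restriction to $\Lambda_+$ of the matrix in (\ref{Zdef}). Since $D_{xy}=\epsilon_xU_{xy}$, identifying $\Lambda_-$ with $\Lambda_+$ through $\theta$ puts the full matrix in the form
\[
 \begin{pmatrix}A&C_1\\-C_2&B^*\end{pmatrix},\qquad A=A(u,\mu),\quad B=A(u',\mu\circ\theta),\quad C_1=C_2=1_\partial .
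\]
Here $1_\partial$ is the projection onto the coordinates at $\partial$. Write $\wedge M$ for the action of a matrix on the full exterior algebra, so that $\det(1+M)=\Tr\wedge M$. Let $\widehat A$ be the compression of $\det A\cdot\wedge(A^{-1})$ to the exterior algebra of the coordinates at $\partial$. By Jacobi's identity its entry $\widehat A_{II'}$, $|I|=|I'|$, is up to sign the minor of $A$ with columns $I$ and rows $I'$ deleted. In particular it is a polynomial in $A$. For any $C_1,C_2$ supported on $\partial$, taking a Schur complement gives
\begin{equation}\label{wedge}
 \det\begin{pmatrix}A&C_1\\-C_2&B^*\end{pmatrix}=\Tr\big[(\wedge C_2)\,\widehat A\,(\wedge C_1)\,\widehat B^*\big].
\end{equation}
Consequently
\begin{equation}\label{RP}
 Z(\mu)=\sum_{I,I'}\big(\widehat A_{II'}(\cdot,\mu),\widehat A_{II'}(\cdot,\mu\circ\theta)\big).
\end{equation}

We use the chessboard estimate of \cite{FILS} in the following form.

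\begin{lemma}\label{chess}
Let $\cZ$ be a complex valued function of configurations $\omega$ on a discrete torus with even sides and $\ell$ sites. Suppose that $\cZ$ is positive on constant configurations, and that $|\cZ(\omega)|^2\leq\cZ(\omega^+)\cZ(\omega^-)$ for every cut. Then
\[
 |\cZ(\omega)|\leq\prod_x\cZ(\text{the constant }\omega_x)^{1/\ell}.
\]
\end{lemma}
\begin{proof}
Maximise the ratio of the two sides over configurations with values in a given finite set. If $\omega$ is a maximiser then so are $\omega^\pm$. A run of identical layers can be doubled by reflecting at its end. Doing this repeatedly, in each direction in turn, produces a constant maximiser, for which the ratio is $1$.
\end{proof}

\begin{lemma}\label{const}
If $\mu$ is constant then $Z(0)\leq Z(\mu)\leq e^{2an\|\mu\|}Z(0)$.
\end{lemma}
\begin{proof}
The determinant in (\ref{Zratio}) is now $\det(1+(X^*X)^{-1}\otimes\mu\mu^*)$. This gives the lower bound, and reduces the upper bound to the case $\mu=m1_a$ with $m\geq0$. To differentiate with respect to the mass at one site, choose a cut with that site in $\partial$. By (\ref{RP}) the derivative is a sum of $aN$ terms
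\[
 \sum_{I,I'}\big(\partial\widehat A_{II'}/\partial A_{\alpha\alpha},\widehat A_{II'}\big).
\]
The derivative of the minor is $\pm\widehat A_{I\cup\alpha,I'\cup\alpha}$ if $\alpha\notin I\cup I'$, and zero otherwise. By the Cauchy--Schwarz inequality each term is therefore at most $Z(m1_a)$. Summing over the $2V$ sites gives $\frac d{dm}\log Z(m1_a)\leq2an$.
\end{proof}

\subsection{Gaussian Domination}
For $x\in\partial$ let $\Phi_x$ be independent $a\times a$ matrices whose entries are independent centred complex Gaussians of variance $\kappa$. Put $\Phi=\bigoplus_{x\in\partial}1_N\otimes\Phi_x$. The next lemma inserts this common random source on both sides of the cut without losing positivity.

\begin{lemma}\label{noise}
There is $\kappa_0=\kappa_0(a)>0$ such that for $\kappa=\kappa_0/N$ and all $A,B$,
\[
 \det\begin{pmatrix}A&1_\partial\\-1_\partial&B^*\end{pmatrix}
 =\EE_\Phi\Tr\Big[\cT\big(\widehat{A+\Phi}\big)\,\big(\widehat{B+\Phi}\big)^*\Big].
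\]
Here $\cT$ is a linear map, independent of $A$ and $B$, which is positive definite for the Hilbert--Schmidt inner product.
\end{lemma}
\begin{proof}
At each $x\in\partial$ take further independent GUE matrices, $H$ of size $N$ and $H_1,H_2$ of size $a$, all normalised as in $\EE H_{ij}H_{kl}=\kappa\delta_{il}\delta_{jk}$. Perturb the coordinates at $x$ and $\theta x$ by
\[
 \Xi=\begin{pmatrix}1\otimes\Phi_x&H\otimes1+1\otimes H_1\\ H\otimes1-1\otimes H_2&1\otimes\Phi_x^*\end{pmatrix}.
\]
We claim that the covariance of two entries of $\Xi$ is unchanged when their column indices are exchanged. Use $i,j,k,l$ for colours, $r,s,t,w$ for flavours, and a prime for the site $\theta x$. Up to the order of the factors, the only non-zero covariances are
\begin{align*}
 \EE\,\Xi_{ir,js}\,\Xi_{(kt)',(lw)'}&=\EE\,\Xi_{ir,(lw)'}\,\Xi_{(kt)',js}
   =\kappa\,\delta_{ij}\delta_{kl}\delta_{rw}\delta_{st},\\
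 \EE\,\Xi_{ir,(js)'}\,\Xi_{kt,(lw)'}&=\EE\,\Xi_{(ir)',js}\,\Xi_{(kt)',lw}
   =\kappa\,\delta_{il}\delta_{jk}\delta_{rs}\delta_{tw}+\kappa\,\delta_{ij}\delta_{kl}\delta_{rw}\delta_{st},
\end{align*}
and the claim follows. A second derivative of a determinant changes sign under the same exchange. So the second order operator whose exponential performs the Gaussian average annihilates the determinant, and the average over $\Xi$ leaves the determinant unchanged.

Apply (\ref{wedge}) to the perturbed matrix and average over $H,H_1,H_2$. This gives the stated formula, with $\cT$ the tensor product over $x\in\partial$ of the expectations of the self-adjoint maps
\begin{equation}\label{local}
 M\mapsto\wedge(1-H\otimes1+1\otimes H_2)\;M\;\wedge(1+H\otimes1+1\otimes H_1).
\end{equation}
Let $\rho=\|H\|+\|H_1\|+\|H_2\|$. If $\rho\leq1/2$, every eigenvalue of (\ref{local}) is at least $2^{-2aN}$. In all cases its norm is at most $e^{2aN\rho}$. For small $\kappa_0$ the standard tail bound for the norm of a GUE matrix gives $\PP(\rho>s)\leq Ce^{-cNs^2/\kappa_0}$ for $s\geq1/2$. We can thus choose $\kappa_0$ so that, for all $N$,
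\[
 \EE\big[e^{2aN\rho};\,\rho>1/2\big]<2^{-2aN-1}.
\]
The expectation of (\ref{local}) is then positive definite.
\end{proof}

Let $\Delta$ be the lattice Laplacian, $(-\Delta\phi)_x=\sum_{y\sim x}(\phi_x-\phi_y)$.

\begin{proposition}\label{GD}
For all complex $a\times a$ matrix valued functions $\mu,\phi$ on $\Lambda$,
\begin{equation}\label{GDeq}
 |Z(\mu-\Delta\phi)|\leq Z(0)\exp\Big(aN\sum_x\|\mu_x\|+\frac N{2\kappa_0}\sum_{{\rm links}\ xy}\|\phi_x-\phi_y\|_2^2\Big).
\end{equation}
\end{proposition}
\begin{proof}
Put
\[
 \cZ(\mu,\phi)=Z(\mu-\Delta\phi)\exp\Big(-\frac1{2\kappa}\sum_{{\rm links}\ xy}\|\phi_x-\phi_y\|_2^2\Big)
\]
and fix a cut. Let $[\cdot,\cdot]$ be the tensor product of the form (\ref{form}) with the form defined by $\cT$. It is positive semidefinite. Let $F_\pm(\Phi)=\widehat{A+\Phi}$ with $A=A(\cdot,\mu^\pm-\Delta\phi^\pm)$. These are polynomials in $\Phi$, and Lemma \ref{noise} gives
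\[
 Z_\pm:=Z(\mu^\pm-\Delta\phi^\pm)=\EE_\Phi[F_\pm(\Phi),F_\pm(\Phi)].
\]
The source $\mu-\Delta\phi$ differs from the reflected sources only by the contribution of the severed links. Hence
\[
 Z(\mu-\Delta\phi)=\EE_\Phi[F_+(\Phi+h),F_-(\Phi-h)],
\]
where $h_x$ is $\phi_x-\phi_{\theta x}$ for even $x\in\partial$ and its adjoint for odd $x\in\partial$.

Write $\langle h,\Phi\rangle=\sum_x\Tr h_x^*\Phi_x$ and $|h|^2=\langle h,h\rangle$. On holomorphic polynomials in complex Gaussian variables, the adjoint of translation by $-h$ is multiplication by $e^{-\langle h,\Phi\rangle/\kappa}$. Therefore
\[
 Z(\mu-\Delta\phi)=\EE_\Phi\big[e^{-\langle h,\Phi\rangle/\kappa}F_+(\Phi+h),F_-(\Phi)\big].
\]
The change of variables $\Phi\mapsto\Phi-h$ shows that the first argument has squared norm $e^{|h|^2/\kappa}Z_+$. Thus
\[
 |Z(\mu-\Delta\phi)|\leq e^{|h|^2/2\kappa}(Z_+Z_-)^{1/2},
\]
which is the inequality $|\cZ(\mu,\phi)|^2\leq\cZ(\mu^+,\phi^+)\cZ(\mu^-,\phi^-)$. Now apply Lemma \ref{chess} to $\omega_x=(\mu_x,\phi_x)$, and bound the constant configurations by Lemma \ref{const}.
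\end{proof}

\section{Correlations of the Inverse Dirac Operator}

From now on $d\geq3$, $a\geq2$ and $N\geq2$. Put
\begin{equation}
 R=(nX)^{-1},\qquad P=R^*R ,
\end{equation}
so that the eigenvalues of $P$ are $(ns_j)^{-2}=4\Sigma^2/\xi_j$. Let $\Pi_x$ be $V$ times the projection onto the $N$ coordinates at the site $x$. The average of $\Pi_x$ over either sublattice is the identity on that sublattice. For a function $\alpha$ on a sublattice write $\Pi(\alpha)=\sum_x\alpha(x)\Pi_x$.

\begin{proposition}\label{four}
Let $\alpha_1,\alpha_2$ be real functions on the even sites and $\gamma_1,\gamma_2$ real functions on the odd sites, each of $\ell^1$ norm at most $2$. With $m_{ik}=R\,\Pi(\alpha_i)R^*\,\Pi(\gamma_k)$ we have
\[
 |\EE\Tr m_{11}\Tr m_{22}|+|\EE\Tr(m_{11}m_{22})|\leq C .
\]
If one of the four functions has sum zero, the bound improves to $CN^{-1/2}$.
\end{proposition}
\begin{proof}
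Let $E_1,E_2,E_1',E_2'$ be $a\times a$ matrix units, and take
\[
 J_{\rm e}=\frac1n\sum_{i=1}^2z_i\,\Pi(\alpha_i)\otimes E_i,\qquad
 J_{\rm o}=\frac1n\sum_{k=1}^2z_k'\,\Pi(\gamma_k)\otimes E_k' .
\]
Then (\ref{Zratio}) is the polynomial
\begin{equation}\label{poly}
 \EE\det\Big(1+\sum_{i,k}z_iz_k'\,m_{ik}\otimes E_iE_k'\Big).
\end{equation}
The second order term of $\det(1+M)$ is $\frac12((\Tr M)^2-\Tr M^2)$. So the coefficient of $z_1z_2z_1'z_2'$ in (\ref{poly}) is
\[
\begin{array}{ll}
 \EE\Tr m_{11}\Tr m_{22}&\text{if }(E_1,E_1',E_2,E_2')=(e_{11},e_{11},e_{22},e_{22}),\\[2pt]
 -\EE\Tr(m_{11}m_{22})&\text{if }(E_1,E_1',E_2,E_2')=(e_{11},e_{12},e_{22},e_{21}).
\end{array}
\]
When the four variables have modulus at most $1$ we have $\sum_x\|\mu_x\|\leq8/N$. By (\ref{GDeq}) with $\phi=0$ the polynomial is then bounded by $C$, and Cauchy's estimate gives the first claim.

Suppose that $\alpha_1$ has sum zero; the other cases are the same. Its part $N^{-1}z_1\alpha_1E_1$ of the source can be written as $-\Delta\phi$. By Fourier transformation, summing over the non-zero momenta $p$ of the torus,
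\[
 \sum_{{\rm links}\ xy}\|\phi_x-\phi_y\|_2^2\leq\frac{4|z_1|^2}{N^2L^d}\sum_{p\neq0}\frac1{\sum_i(2-2\cos p_i)}\leq\frac{C|z_1|^2}{N^2},
\]
because $d\geq3$. By (\ref{GDeq}) the polynomial stays bounded in the larger disc $|z_1|\leq N^{1/2}$. Cauchy's estimate now gains the factor $N^{-1/2}$.
\end{proof}

For an even site $x$ and an odd site $y$ define
\begin{gather*}
 b=R^*(\Pi_y-1)R,\qquad b'=R(\Pi_x-1)R^*,\qquad g=\Pi_y^{1/2}R\,\Pi_x^{1/2},\\
 \cE=|\Tr b|+|\Tr b'|+|\Tr b\Pi_x|+\|b\|_2+\|b'\|_2+\|b\,\Pi_x^{1/2}\|_2,\qquad \cM=1+\Tr P+\cE .
\end{gather*}
Thus $g$ is $N^{-1}$ times the $(y,x)$ block of $X^{-1}$. Note that
\begin{equation}\label{M}
 \|R\,\Pi_x^{1/2}\|_2^2\leq\cM,\qquad\|\Pi_y^{1/2}R\|_2^2\leq\cM,\qquad\big|\,\|g\|_2^2-\Tr P\,\big|\leq\cE .
\end{equation}

\begin{corollary}\label{QUE}
Uniformly in $x$ and $y$,
\[
 \EE\,\cE^2\leq CN^{-1/2},\qquad\EE\,\cM^2\leq C,\qquad\EE\|g\|_1\leq C\log N .
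\]
\end{corollary}
\begin{proof}
The squares of $\Tr P$ and of each term of $\cE$ are of the types in Proposition \ref{four}. For the terms of $\cE$ one of the functions is $\delta_x-1/V$ or $\delta_y-1/V$, which has sum zero. This proves the first two bounds.

For the third, take $\mu=(t/N)1_a$ at $x$ and $y$ and zero elsewhere. Then (\ref{Zratio}) and (\ref{GDeq}) give $\EE\det(1+t^2g^*g)^a\leq e^{2at}$, and so $\EE\log\det(1+t^2g^*g)\leq2t$. The expected number of singular values of $g$ exceeding $s$ is therefore at most $3/s$. As $g$ has rank at most $N$,
\[
 \EE\|g\|_1\leq1+\int_{1/N}^1\frac{3\,ds}s+\EE\|g\|_2^2\leq C\log N .\qedhere
\]
\end{proof}

\section{The Flux through a Link}

We now assume (\ref{regime}), take $N$ large, and put
\begin{equation}\label{eta}
 \eta=\Big(\frac{\beta+\log N}N\Big)^{1/5}\to0 .
\end{equation}
Each site meets $q$ links. The aim of this section is to show that the determinant draws a fraction close to $1/q$ of its degree at a site from each of them.

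\subsection{A Free Energy Bound}
The links which join first coordinates $2i$ and $2i+1$ form a perfect matching of $\Lambda$; we call them dominoes. For real $|\zeta|\leq1$ let $X[\zeta]$ be $X$ with every domino multiplied by $e^\zeta$, and put
\[
 F_\zeta=\log\det\big(X[\zeta]X[\zeta]^*+\eta^2\big).
\]

\begin{lemma}\label{free}
We have
\[
 \int e^{S+aF_\zeta}\,dU\leq Z(0)\exp\Big(n\big(2a\zeta/q+C\zeta^2+C\eta\big)\Big).
\]
\end{lemma}
\begin{proof}
We begin with one flavour and the Haar measure. Expand $e^{F_\zeta}$ as a weighted sum of squared minors of $X[\zeta]$, and expand each minor into products of minors of the links. Distinct minors of a Haar unitary are orthogonal, and one of order $k$ has mean square $\binom Nk^{-1}$. Counting the choices of rows and columns gives the formula of Rossi and Wolff \cite{RW},
\begin{equation}\label{RW}
 \int e^{F_\zeta}dU=\sum_{(k_e)}\ \prod_x\frac{N!\,\eta^{N-k_x}}{(N-k_x)!}\ \prod_eb_{k_e}e^{2\zeta_ek_e},\qquad b_k=\frac{(N-k)!}{N!\,k!}.
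\end{equation}
Here the $k_e$ are non-negative integers with $k_x:=\sum_{e\ni x}k_e\leq N$, and $\zeta_e$ is $\zeta$ on dominoes and zero on other links.

Put $r=\Sigma N$. Since $\eta^l/l!\leq r^{-l}e^{r\eta}$, the sum (\ref{RW}) is at most
\[
 \big(N!\,r^{-N}e^{r\eta}\big)^{2V}\prod_e\sum_{k=0}^Nb_kr^{2k}e^{2\zeta_ek}.
\]
The links split into $q$ perfect matchings, so there is a term with all $k_x=N$ and all $|k_e-N/q|\leq1$. Taking $\eta=\zeta=0$ in (\ref{RW}) and keeping this term,
\[
 \int|\det X|^2dU\geq\big(N!\,r^{-N}\big)^{2V}\prod_eb_{k_e}r^{2k_e}.
\]
By Stirling's formula $\log(b_kr^{2k})=N\varphi(k/N)+O(\log N)$, where
\[
 \varphi(s)=(1-s)\log(1-s)-s\log s+2s+s\log\Sigma^2,\qquad\varphi'(s)=\log\frac{\Sigma^2}{s(1-s)} .
\]
As $\Sigma^2=q^{-1}(1-q^{-1})$, the only local maxima of $\varphi$ on $[0,1]$ are at $1/q$ and at $1$. Moreover $\varphi(1/q)-\varphi(1)=\log q-2+2/q$, which is positive for $q\geq6$. Hence $\varphi(s)\leq\varphi(1/q)-c(s-1/q)^2$. Comparing the two bounds and using $|\det X|^2\leq e^{F_0}$, we obtain
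\begin{equation}\label{annealed}
 \int e^{F_\zeta}dU\leq e^{n(2\zeta/q+C\zeta^2+C\eta)}\int e^{F_0}dU .
\end{equation}

To include the action we use the concentration theorem of Meckes and Meckes \cite{MM}. If $F$ is $\lambda$-Lipschitz on a product of copies of $U(N)$, for the $\ell^2$ sum of the Hilbert--Schmidt metrics, then the set where $F$ differs from its Haar mean $\bar F$ by more than $s$ has Haar measure at most $2e^{-cNs^2/\lambda^2}$. Since $\|(XX^*+\eta^2)^{-1}X\|\leq1/2\eta$ for any matrix $X$, we may take $\lambda=C\sqrt n/\eta$ for $F_\zeta$. Thus $\log\int e^{F_0}dU\leq\bar F_0+Cn/(N\eta^2)$. With Jensen's inequality and (\ref{annealed}) this bounds $\bar F_\zeta-\bar F_0$, and a second use of concentration gives
\[
 F_\zeta-F_0\leq n\big(2\zeta/q+C\zeta^2+C\eta\big)
\]
outside a set of Haar measure at most $4e^{-cN\eta^4n}$.

Everywhere we have $|S|+|F_\zeta|+|F_0|\leq Cn(\beta+\log N)=CN\eta^5n$. The exceptional set therefore contributes at most $4e^{-cN\eta^4n/2}\int e^{S+aF_0}dU$ to the integral in the lemma, which is negligible since $N\eta^4\to\infty$. Finally, by Lemma \ref{const},
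\[
 \int e^{S+aF_0}dU=Z(\eta1_a)\leq e^{2an\eta}Z(0).\qedhere
\]
\end{proof}

\subsection{Concentration of the Flux}
Fix a domino $e=xy$, with $x$ even. Let $\hat U$ be the $n\times n$ matrix with $VU_{xy}$ in the block $(x,y)$ and zeros elsewhere.

\begin{proposition}\label{flux}
There is a random variable $\cF\geq0$ with $\EE\,\cF^2\to0$ such that
\begin{align*}
 |\Tr\hat UR-1/q|&\leq\cF,&\|R\hat UR\|_2&\leq\cF\,(1+\|R\|_2),\\
 |\Tr(\hat UR\hat UR)|&\leq C(\cF+\cF^2),&\|R\hat UR\hat UR\|_2&\leq C(\cF+\cF^2)(1+\|R\|_2).
\end{align*}
\end{proposition}
\begin{proof}
For real $\zeta$ let $X_\zeta$ be $X$ with only the link $e$ multiplied by $e^\zeta$, and put
\[
 W(\zeta,\zeta')=\int e^S\det\big(X_\zeta X_{\zeta'}^*+n^{-2}\big)^a\,dU .
\]
This is (\ref{Zdef}) with the constant source $n^{-1}1_a$ and a modified link. We represent it in three ways.

First take the cut through $e$. The matrices $C_1,C_2$ in (\ref{wedge}) are diagonal, so the non-negative terms of (\ref{RP}) are multiplied by $e^{\zeta\ell+\zeta'\ell'}$. Here $\ell$ and $\ell'$ count the elements of the two index sets lying at the end of $e$. Thus
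\begin{equation}\label{laplace}
 W(\zeta,\zeta')/W(0,0)=\big\langle e^{\zeta\ell+\zeta'\ell'}\big\rangle
\end{equation}
for a probability distribution $\langle\cdot\rangle$ of a pair $(\ell,\ell')\in[0,aN]^2$.

Second, the Cauchy--Binet formula gives
\begin{equation}\label{CB}
 W(\zeta,\zeta')=\int e^S\sum_\alpha G_\alpha(X_\zeta)\overline{G_\alpha(X_{\zeta'})}\,dU,
\end{equation}
where each $G_\alpha$ is a product of $a$ minors and a power of $1/n$. Among the $G_\alpha$ are $(\det X)^a$ and, up to sign, all the entries of $(\det X)^aR$.

Third, give each domino its own real parameter $\zeta$. The dominoes form a torus with $V$ sites and even sides $L/2,L,\dots,L$. For the cuts which sever no domino, (\ref{RP}) holds as before and gives the hypothesis of Lemma \ref{chess}. Since $1/n\leq\eta$ and $W(0,0)\geq Z(0)$, Lemmas \ref{chess} and \ref{free} yield
\[
 \frac{W(\zeta,\zeta)}{W(0,0)}\leq\Big(\frac1{Z(0)}\int e^{S+aF_\zeta}dU\Big)^{1/V}\leq e^{N(2a\zeta/q+C\zeta^2+C\eta)} .
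\]

By (\ref{CB}) we have $W(\zeta,0)^2\leq W(\zeta,\zeta)W(0,0)$. So (\ref{laplace}) gives
\[
 \big\langle e^{\zeta(\ell-aN/q)}\big\rangle\leq e^{CN(\zeta^2+\eta)},\qquad|\zeta|\leq1 .
\]
Choosing $\zeta=\pm\eta^{1/2}$ shows that $\ell/N\to a/q$ in probability. The same holds for $\ell'$.

Let $\cD=N^{-1}\partial/\partial\zeta$, acting on functions of $X_\zeta$. Apply $(\cD-a/q)^r$, $r=1,2$, in both variables of (\ref{laplace}) and (\ref{CB}), and set $\zeta=\zeta'=0$. As $W(0,0)\leq e^{2a}Z(0)$ by Lemma \ref{const}, we find
\begin{equation}\label{small}
 \frac1{Z(0)}\int e^S\sum_\alpha\big|(\cD-a/q)^rG_\alpha\big|^2dU\to0 .
\end{equation}
Now $\cD\log\det X=\Tr\hat UR$, $\cD R=-R\hat UR$ and $\cD\hat U=\hat U/N$. Put
\[
 \delta=a(\Tr\hat UR-1/q),\qquad\delta_2=\delta^2+\cD\delta .
\]
Keeping in (\ref{small}) only $(\det X)^a$ and the entries of $(\det X)^aR$, we see that
\[
 \cF:=N^{-1}+|\delta|+|\delta_2|+\|\delta R+\cD R\|_2+\|\delta_2R+2\delta\,\cD R+\cD^2R\|_2
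\]
satisfies $\EE\,\cF^2\to0$. The first two stated bounds are immediate. The other two follow from
\[
 \Tr(\hat UR\hat UR)=N^{-1}\Tr\hat UR-a^{-1}\cD\delta,\qquad 2R\hat UR\hat UR=\cD^2R+N^{-1}R\hat UR .\qedhere
\]
\end{proof}

\section{Hard Edge Scaling}

\subsection{The Loop Equation}
Fix $K\geq1$ and $t_1,\dots,t_K>0$; constants may now also depend on these. Put
\[
 Q_i=P(1+t_iP)^{-1},\qquad\Psi=\prod_{i=1}^K\det(1+t_iP)^{-1}.
\]

\begin{proposition}\label{loop}
Under (\ref{regime}),
\[
 \EE\,\Psi\Big[\Sigma^2-a\Tr Q_1-t_1(\Tr Q_1)^2-\sum_{i=1}^Kt_i\Tr Q_1Q_i\Big]\to0 .
\]
\end{proposition}
\begin{proof}
Let $\cX=nX$, so that $Q_i=(\cX\cX^*+t_i)^{-1}$. Define $Q_1'=(\cX^*\cX+t_1)^{-1}$ and
\begin{equation}\label{YM}
 Y_i=\cX^*Q_i=R-t_iRY_i^*R,\qquad M=aR+\sum_it_iRY_i^*R .
\end{equation}
Note that $Y_i^*R=Q_i$. The differentials we need are
\[
 dY_1=-Y_1\,d\cX\,Y_1+t_1Q_1'\,d\cX^*\,Q_1,\qquad d\log\big(\Psi|\det X|^{2a}\big)=2\,{\rm Re}\Tr(M\,d\cX).
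\]

Let $U=U_{xy}$ be the link of Proposition \ref{flux}. By invariance of Haar measure, the vector fields $\sum_l(U_{il}\,\partial/\partial U_{kl}-\bar U_{kl}\,\partial/\partial\bar U_{il})$ integrate any smooth function to zero. Applying this to $U_{kj}F$ and summing over $k$ gives
\[
 N\int U_{ij}F\,dU=\int\Big(\frac{\partial F}{\partial\bar U_{ij}}-\sum_{k,l}U_{il}U_{kj}\frac{\partial F}{\partial U_{kl}}\Big)dU .
\]
Take $F=(Y_1)_{ji}\Psi|\det X|^{2a}e^S$, which is smooth also where $X$ is singular. Sum over $i$ at $x$ and $j$ at $y$, and multiply by $V/N$. With $\nu=\Tr\hat UY_1$ the result is
\begin{multline}\label{SD}
 \EE\,\Psi\big[\nu-\nu^2+\Tr(\hat UY_1\hat UM)\big]\\
 =\EE\,\Psi\big[t_1\Tr(\Pi_xQ_1)\Tr(\Pi_yQ_1')+\Tr(\Pi_yY_1\Pi_xM^*)\big]+\mathcal W,
\end{multline}
where $\mathcal W$ comes from the derivatives of $S$. We treat $\mathcal W$, the left side and the right side in turn.

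The part of $S$ involving $U$ is $-\beta\,{\rm Re}\Tr(U\mathcal S)$, where $\mathcal S$ is a sum of $2(d-1)$ unitary matrices. Hence by (\ref{YM}), (\ref{M}) and the bound $\|Y_1\|\leq C$,
\[
 |\mathcal W|\leq\frac{C\beta}N\,\EE\|\Pi_y^{1/2}Y_1\Pi_x^{1/2}\|_1\leq\frac{C\beta}N\,\EE\big(\|g\|_1+\cM\big).
\]
By Corollary \ref{QUE} this is at most $C\beta N^{-1}\log N$, which tends to zero.

The weight $\Psi$ absorbs large factors. Indeed, with $\omega=t_1\Tr Q_1$, the inequality $(1+s)^{-1}\leq e^{-s/(1+s)}$ applied to the eigenvalues of $t_1P$ gives $\Psi\leq e^{-\omega}$ and $\Psi t_1\Tr P\leq\omega e^{1-\omega}$. Also $\|Y_i\|_2^2\leq C\omega$. Therefore
\begin{equation}\label{absorb}
 \Psi\,(1+\|R\|_2)^2\Big(1+\Tr Q_1+\sum_i\|Y_i\|_2\Big)^2\leq C .
\end{equation}

On the left side of (\ref{SD}), formula (\ref{YM}) gives $\nu=\Tr\hat UR-t_1\Tr(Y_1^*R\hat UR)$. It also shows that $\Tr(\hat UY_1\hat UM)$ is a linear combination of
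\[
 \Tr(\hat UR\hat UR),\qquad\Tr(Y_i^*R\hat UR\hat UR),\qquad\Tr(Y_1^*R\hat UR\,Y_i^*R\hat UR).
\]
By Proposition \ref{flux} and (\ref{absorb}), the integrand on the left differs from $\Psi(q^{-1}-q^{-2})=\Psi\Sigma^2$ by at most $C(\cF+\cF^2)$. The expectation of this error tends to zero.

On the right side we remove the factors $\Pi_x$ and $\Pi_y$. Let $\varphi(s)=s(\varphi_0+\psi(s))$, with $\varphi_0$ constant and $|\psi(s)|\leq C\min(s,1)$. Then $\varphi(P)=R^*(\varphi_0+\psi(RR^*))R$, and so
\begin{equation}\label{remove}
 \big|\Tr(\Pi_x-1)\varphi(P)\big|=\big|\varphi_0\Tr b'+\Tr b'\psi(RR^*)\big|\leq C\cE\,(1+\|R\|_2).
\end{equation}
The same bound holds for $\Tr(\Pi_y-1)\varphi(RR^*)$. Taking $\varphi(s)=s/(1+t_1s)$ and using (\ref{absorb}),
\[
 \Psi\,\big|\Tr(\Pi_xQ_1)\Tr(\Pi_yQ_1')-(\Tr Q_1)^2\big|\leq C(\cE+\cE^2).
\]
For the remaining term put $\tilde Q=\sum_it_iQ_i$, so that $Y_1=R(1-t_1Q_1)$ and $M=R(a+\tilde Q)$. Since $R^*\Pi_yR=P+b$ and $P(1-t_1Q_1)=Q_1$,
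\[
 \Tr(\Pi_yY_1\Pi_xM^*)=\Tr\big[\Pi_x(a+\tilde Q)Q_1\big]+\Tr\big[b(1-t_1Q_1)\Pi_x(a+\tilde Q)\big].
\]
By (\ref{remove}) the first trace is $a\Tr Q_1+\sum_it_i\Tr Q_1Q_i+O(\cE\cM)$. In the second, $Q_i^2\leq CP$ and (\ref{M}) give $\|\Pi_x^{1/2}Q_i\|_2^2\leq C\cM$. Multiplying out, that trace is at most
\[
 C\big(|\Tr b\Pi_x|+\|b\,\Pi_x^{1/2}\|_2\,\cM^{1/2}+\|b\|_2\,\cM\big)\leq C\cE\cM .
\]
By Corollary \ref{QUE} all these errors have expectation $O(N^{-1/4})$.
\end{proof}

\subsection{Identification of the Limit}
Let $\Gamma$ be an $n\times K$ matrix of independent standard complex Gaussians, independent of $U$, and put
\begin{equation}
 w=\Gamma^*P\,\Gamma .
\end{equation}
The loop equation is an approximate form of the integration by parts identity for the Wishart distribution (compare \cite{Ha}). We show that it determines the limit of $w$.

\begin{proposition}\label{wishart}
Under (\ref{regime}), $w$ converges in distribution to $\Sigma^2v^{-1}$, where $v$ is a $K\times K$ positive definite matrix with density proportional to $(\det v)^ae^{-\Tr v}$.
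\end{proposition}
\begin{proof}
The laws of $w$ are tight, since $\EE\Tr w=K\,\EE\Tr P\leq C$. Let $\pi$ be a subsequential limit, and let $T={\rm diag}(t_1,\dots,t_K)$. The average of $e^{-\Tr Tw}$ over $\Gamma$ is $\Psi$. Under this weight the columns of $\Gamma$ are independent Gaussian vectors with covariances $(1+t_iP)^{-1}$. Wick's formula then gives
\begin{align*}
 \EE_\Gamma\,w_{11}e^{-\Tr Tw}&=\Psi\Tr Q_1,\\
 \EE_\Gamma\,(wTw)_{11}e^{-\Tr Tw}&=\Psi\Big[t_1(\Tr Q_1)^2+\sum_it_i\Tr Q_1Q_i\Big],
\end{align*}
while the off-diagonal entries average to zero. The law of $w$ is invariant under unitary conjugation. Hence Proposition \ref{loop} implies that
\[
 \int\big(\Sigma^2-aw-wTw\big)e^{-\Tr Tw}\,d\pi(w)=0
\]
for every positive definite $T$, the integrand being bounded and continuous on the cone $w\geq0$.

Define the gradient by $dF=\Tr(\nabla F\,dw)$. The last display is the case $F=e^{-\Tr Tw}$ of
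\begin{equation}\label{stein}
 \int\big[(\Sigma^2-aw)F+w(\nabla F)w\big]\,d\pi(w)=0 .
\end{equation}
A tempered distribution supported in the cone is determined by its Laplace transform. So (\ref{stein}) holds for all smooth compactly supported $F$.

We first show that $\pi$ gives no mass to singular matrices. Let $\chi\geq0$ be smooth with compact support. In the $(i,j)$ entry of (\ref{stein}) take $F=\chi\cdot\varepsilon((w+\varepsilon)^{-1})_{ji}$, and sum over $i,j$. The derivative of the inverse contributes $-\varepsilon\chi\,(\Tr w(w+\varepsilon)^{-1})^2$, which is $O(\varepsilon)$. The terms containing $aw$ and $\nabla\chi$ are also $O(\varepsilon)$. Letting $\varepsilon\to0$ leaves
\[
 \Sigma^2\int\chi\,\dim\ker w\,d\pi=0,
\]
so $\pi$ is carried by the open cone.

There we change variables to $v=\Sigma^2w^{-1}$, for which $w(\nabla_wF)w=-\Sigma^2\nabla_vF$. Equation (\ref{stein}) becomes
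\[
 \int\big[(1-av^{-1})F-\nabla_vF\big]d\pi=0 .
\]
This says that $(\det v)^{-a}e^{\Tr v}\pi$ has zero gradient in the sense of distributions. It is therefore a constant multiple of Lebesgue measure on the cone.
\end{proof}

\begin{theorem}\label{main}
Let $d\geq3$, $a\geq2$ and $k\geq1$ be fixed integers. Along any sequence with $N\to\infty$ and $\beta N^{-1}\log N\to0$, and with arbitrary $L\in4\ZZ_{>0}$, the scaled Dirac eigenvalues (\ref{scaled}) of the gauge theory (\ref{model}) satisfy
\[
 (\xi_1,\dots,\xi_k)\longrightarrow(x_1,\dots,x_k)
\]
in distribution, where $x_1<x_2<\cdots$ are the points of ${\rm HE}_a$.
\end{theorem}
\begin{proof}
The matrix $w/K$ has the same non-zero eigenvalues as $P^{1/2}\Gamma\Gamma^*P^{1/2}/K$. The latter is an average of $K$ independent matrices of mean $P$, and
\[
 \EE\,\big\|P^{1/2}\Gamma\Gamma^*P^{1/2}/K-P\big\|_2^2=\EE(\Tr P)^2/K\leq C/K ,
\]
where $C$ depends only on $d$ and $a$. By Weyl's inequality the $j$th largest eigenvalue of $P$, which is $4\Sigma^2/\xi_j$, is within $CK^{-1/2}$ in $L^2$ of the $j$th largest eigenvalue of $w/K$.

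For fixed $K\geq k$, Proposition \ref{wishart} shows that the $k$ largest eigenvalues of $w/K$ converge jointly to $4\Sigma^2/(4K\lambda_j)$, $j\leq k$, with $\lambda_j$ drawn from ${\rm LUE}_{K,a}$. Now let $K\to\infty$ and use (\ref{HE}). We conclude that $(1/\xi_j)_{j\leq k}$ converges to $(1/x_j)_{j\leq k}$. The limits are positive and finite, so the theorem follows.
\end{proof}

Since the sequence of lattices is arbitrary and the law of $x_2-x_1$ is continuous, this proves (\ref{spacing}). The same estimates describe the eigenvectors and the order parameter.

\begin{corollary}\label{LRO}
Under the conditions of Theorem \ref{main} the following hold, uniformly in the even site $x$ and the odd site $y$.

(i) Let $f_j$ be the unit left singular vector of $X$ belonging to $s_j$, and let $f_j(x)\in\mathbb C^N$ be its component at $x$. For fixed $j$ we have $V|f_j(x)|^2\to1$ in probability.

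(ii) We have
\[
 N^{-2}\,\EE\,\|(X^{-1})_{yx}\|_2^2\to\Sigma^2/a .
\]
Consequently there are $N_0$ and $\beta_0>0$, depending only on $d$ and $a$, such that the left side is at least $\Sigma^2/2a$ for all $N\geq N_0$, all $\beta\leq\beta_0N/\log N$, and all $L$, $x$, $y$.
\end{corollary}
\begin{proof}
The diagonal element of $b'$ in the $j$th right singular vector of $X$ is $(4\Sigma^2/\xi_j)(V|f_j(x)|^2-1)$. As $\|b'\|_2\to0$ in probability and $\xi_j$ is tight, (i) follows.

The left side in (ii) is $\EE\|g\|_2^2$. By (\ref{M}) and Corollary \ref{QUE} it differs from $\EE\Tr P$ by $O(N^{-1/4})$. For $K=1$ we have $\EE\Tr P=\EE w$ and $\EE w^2\leq2\,\EE(\Tr P)^2\leq C$. So Proposition \ref{wishart} gives $\EE w\to\Sigma^2\,\EE v^{-1}=\Sigma^2/a$. If the last assertion failed, there would be a sequence satisfying (\ref{regime}) which contradicts this limit.
\end{proof}

\begin{remark}
By (\ref{Zratio}), $\EE\|(X^{-1})_{yx}\|_2^2$ is the mixed derivative of $Z(\mu)/Z(0)$ with respect to the masses of one flavour at $x$ and at $y$. It is thus the two-point function of the chiral order parameter. Part (ii) establishes chiral long range order at fixed $N$, with several flavours and a non-zero Wilson coupling, and so complements \cite{SS}. The limit $\EE\Tr P\to\Sigma^2/a$ is the first of the sum rules in \cite{LS}.
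\end{remark}

\begin{remark}
Sections 2 and 3 hold for every $\beta\geq0$. Strong coupling is used only in Lemma \ref{free} and in the estimate of $\mathcal W$ in (\ref{SD}). The condition $a\geq2$ is used only in Proposition \ref{four}, where two flavours are needed to isolate the four-point functions.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AS} A. Altland and B.~D. Simons, Field theory of the random flux model, \emph{Nuclear Phys. B} 562 (1999), 445--476.

\bibitem{BB} M.~E. Berbenni-Bitsch, S. Meyer, A. Sch\"afer, J.~J.~M. Verbaarschot and T. Wettig, Microscopic universality in the spectrum of the lattice Dirac operator, \emph{Phys. Rev. Lett.} 80 (1998), 1146--1149.

\bibitem{DYYY} S. Dubova, F. Yang, H.-T. Yau and J. Yin, Delocalization of non-mean-field random matrices in dimensions $d\geq3$, preprint, 2025.

\bibitem{Fo} P.~J. Forrester, The spectrum edge of random matrix ensembles, \emph{Nuclear Phys. B} 402 (1993), 709--728.

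\bibitem{FRS} P.~J. Forrester, A.~A. Rahman and B.-J. Shen, The random matrix hard edge --- applications, exact PDFs and large $N$ expansions, arXiv:2611.10990.

\bibitem{FW} P.~J. Forrester and N.~S. Witte, The distribution of the first eigenvalue spacing at the hard edge of the Laguerre unitary ensemble, \emph{Kyushu J. Math.} 61 (2007), 457--526.

\bibitem{FILS} J. Fr\"ohlich, R. Israel, E.~H. Lieb and B. Simon, Phase transitions and reflection positivity I, \emph{Comm. Math. Phys.} 62 (1978), 1--34.

\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, \emph{Comm. Math. Phys.} 50 (1976), 79--95.

\bibitem{Ha} L.~R. Haff, An identity for the Wishart distribution with applications, \emph{J. Multivariate Anal.} 9 (1979), 531--544.

\bibitem{HC} H. He and G. Cheng, The smallest singular value of a random sign matrix: the Spielman--Teng conjecture, arXiv:2611.32090.

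\bibitem{KMNP} H. Kluberg-Stern, A. Morel, O. Napoly and B. Petersson, Spontaneous chiral symmetry breaking for a $U(N)$ gauge theory on a lattice, \emph{Nuclear Phys. B} 190 (1981), 504--518.

\bibitem{LS} H. Leutwyler and A. Smilga, Spectrum of Dirac operator and role of winding number in QCD, \emph{Phys. Rev. D} 46 (1992), 5607--5632.

\bibitem{Li} E.~H. Lieb, Flux phase of the half-filled band, \emph{Phys. Rev. Lett.} 73 (1994), 2158--2161.

\bibitem{MM} E.~S. Meckes and M.~W. Meckes, Spectral measures of powers of random matrices, \emph{Electron. Commun. Probab.} 18 (2013), no. 78.

\bibitem{OTV} J.~C. Osborn, D. Toublan and J.~J.~M. Verbaarschot, From chiral random matrix theory to chiral perturbation theory, \emph{Nuclear Phys. B} 540 (1999), 317--344.

\bibitem{OS} K. Osterwalder and E. Seiler, Gauge field theories on a lattice, \emph{Ann. Physics} 110 (1978), 440--471.

\bibitem{RW} P. Rossi and U. Wolff, Lattice QCD with fermions at strong coupling: a dimer system, \emph{Nuclear Phys. B} 248 (1984), 105--122.

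\bibitem{SSS} A. Sah, J. Sahasrabudhe and M. Sawhney, On the Spielman--Teng conjecture, arXiv:2405.20308.

\bibitem{SS} M. Salmhofer and E. Seiler, Proof of chiral symmetry breaking in strongly coupled lattice gauge theory, \emph{Comm. Math. Phys.} 139 (1991), 395--431.

\bibitem{SV} E.~V. Shuryak and J.~J.~M. Verbaarschot, Random matrix theory and spectral sum rules for the Dirac operator in QCD, \emph{Nuclear Phys. A} 560 (1993), 306--320.

\bibitem{TV} T. Tao and V. Vu, Random matrices: the distribution of the smallest singular values, \emph{Geom. Funct. Anal.} 20 (2010), 260--297.

\bibitem{TW} C.~A. Tracy and H. Widom, Level spacing distributions and the Bessel kernel, \emph{Comm. Math. Phys.} 161 (1994), 289--309.

\bibitem{Ve} J.~J.~M. Verbaarschot, Spectrum of the QCD Dirac operator and chiral random matrix theory, \emph{Phys. Rev. Lett.} 72 (1994), 2531--2533.

\bibitem{YY} H.-T. Yau and J. Yin, Delocalization of one-dimensional random band matrices, arXiv:2501.01718.

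\end{thebibliography}

\end{document}
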